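\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amsmath,amssymb}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Moduli and smooth rigidity]
{Moduli and smooth rigidity of partially hyperbolic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $C^\infty$ partially hyperbolic diffeomorphisms with one-dimensional center on closed manifolds of any dimension $d\geq 3$.
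In the open set where the strong foliations are robustly minimal and periodic points of two indices coexist, we find a $C^\infty$-open and dense subset in which every conjugating homeomorphism is a $C^\infty$ diffeomorphism.
No matching of periodic data is assumed.
With a theorem of Crovisier and Potrie, this shows that a typical transitive partially hyperbolic diffeomorphism with one-dimensional center is either Anosov or rigid in this sense.
On $3$-manifolds, the coordinates of the homoclinic points of one periodic orbit form a complete set of moduli for the rigid class.
\end{abstract}

\maketitle

A structurally stable diffeomorphism is topologically conjugate to all of its neighbors, so its conjugacy class does not determine multipliers, Lyapunov exponents or dimensions.
Away from structural stability some of this information survives.
A quantity attached to the members of a class of diffeomorphisms is called a \emph{modulus} when it agrees on topologically conjugate members, and a family of moduli is \emph{complete} when its agreement forces conjugacy.
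The two basic problems are to decide which differentiable invariants are moduli and to find complete families.

The classical results start from one non-transverse orbit.
Palis \cite{pa} showed that a heteroclinic tangency turns a ratio of logarithms of eigenvalues into a modulus.
De Melo \cite{dm}, Newhouse--Palis--Takens \cite{npt} and Posthumus \cite{po} developed this idea.
Hashimoto, Kiriki and Soma \cite{hks} treated homoclinic tangencies of saddle-foci in dimension three.
For an irrational rotation angle, they proved that the eigenvalues are moduli, that a conjugacy is linear on the local unstable manifold, and hence that the position of a homoclinic point is a modulus.
They also pointed out that complete families seem hard to find outside very special classes of diffeomorphisms.
In these works the hypotheses are not open, and regularity of the conjugacy is obtained only on invariant manifolds of finitely many orbits.

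Global conclusions are known for Anosov flows, where a conjugacy is required to preserve time.
Extending Feldman--Ornstein \cite{fo}, Gogolev and Rodriguez Hertz \cite{gr} proved that a conjugacy between volume-preserving Anosov flows on $3$-manifolds is smooth, except for suspensions with constant roof.
They drew a similar conclusion for isometric circle extensions of area-preserving Anosov maps of $\mathbb T^2$.
Gogolev, Leguil and Rodriguez Hertz \cite{glr} showed that, in an open and dense set of transitive $3$-dimensional Anosov flows, a conjugacy is smooth or exchanges the forward and backward SRB measures.
See \cite{gl,ks} for related results on Anosov systems of higher dimension.

In this paper we treat the two problems for an open class of diffeomorphisms.
Let $M$ be a closed connected manifold of dimension $d\geq3$.
Let $\mathcal{PH}(M)$ be the set of $f\in\mathrm{Diff}^\infty(M)$ having an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-zero bundles, with $\dim E^c=1$, such that for some Riemannian metric and all $z\in M$,
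$$\|Df|_{E^s_z}\|<\min\{1,\|Df|_{E^c_z}\|\},\qquad
\|(Df|_{E^u_z})^{-1}\|^{-1}>\max\{1,\|Df|_{E^c_z}\|\}.$$
The bundles $E^s$, $E^u$ are tangent to the strong foliations $\F^s$, $\F^u$.
A foliation is \emph{minimal} if all its leaves are dense.
A point $p$ of period $N$ is \emph{center-expanding} or \emph{center-contracting} according as $\|Df^N|_{E^c_p}\|>1$ or $<1$.
We denote by $\U(M)$ the $C^\infty$-interior of the set of $f\in\mathcal{PH}(M)$ such that
\begin{itemize}
\item $\F^s$ and $\F^u$ are minimal, and
\item $f$ has a center-expanding and a center-contracting periodic point.
\end{itemize}
By \cite{bd,bdu,cp}, $\U(M)$ is non-empty when $M$ is a torus $\mathbb T^d$ $(d\geq 3)$ or carries a transitive Anosov flow.

Our first theorem gives conclusions like those of \cite{hks} without any tangency.

\begin{mtheorem}\label{thm_A}
For every $M$ there is a $C^\infty$-open and dense subset $\G(M)$ of $\U(M)$ with the following property.
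Let $f\in\G(M)$ and $f'\in\G(M')$, and let $h:M\to M'$ be a homeomorphism with $h\circ f=f'\circ h$.
Let $p$ be a center-expanding periodic point of $f$ whose period $N$ is least possible.
Then:
\begin{enumerate}[\rm (1)]
\item $Df^N(p)$ and $Df'^N(h(p))$ have the same eigenvalues.
\item The restrictions of $h$ to $W^u(p)$ and to $W^s(p)$ are linear in $C^\infty$ linearizing coordinates.
\end{enumerate}
\end{mtheorem}

The main theorem passes from these two submanifolds to all of $M$.

\begin{mtheorem}\label{thm_B}
Every homeomorphism conjugating an element of $\G(M)$ to an element of $\G(M')$ is a $C^\infty$ diffeomorphism.
\end{mtheorem}

Thus \emph{every} differentiable invariant is a modulus in $\G(M)$.
This includes the multipliers of all periodic orbits, the Lyapunov exponents of all invariant measures and the Hausdorff dimensions of all invariant sets.
The two diffeomorphisms need not be close to each other, and no center foliation is assumed to exist.
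We know of no earlier example of an open set of diffeomorphisms in which all conjugacies are smooth.
By the following corollary, this behavior is the typical alternative to hyperbolicity among transitive elements of $\mathcal{PH}(M)$.

\begin{mcorollary}\label{c_C}
There is a set $\mathcal O$, which is $C^\infty$-open and dense in a $C^1$-open and dense subset of $\mathcal{PH}(M)$, with the following property.
If $f,f'\in\mathcal O$ are transitive and conjugate by a homeomorphism $h$, then either both are Anosov or $h$ is a $C^\infty$ diffeomorphism.
\end{mcorollary}

When $\dim E^s=1$, and so on every $3$-manifold, we also obtain a complete set of moduli in $\G(M)$.
It consists of positions of homoclinic points; see Corollary \ref{c_D} in Section \ref{S_PB}.

\begin{remark}
Several ingredients have precedents.
Regularity along the center is transported by stable and unstable holonomies, as in \cite{wi,avw}.
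The functions $a_j,a_{jj},b_i$ of Section \ref{S_reg} are versions of the templates of \cite{tz,epz}.
Templates are used in \cite{glr,gl} to recover eigenvalues from expansions of periods of flows.
Here we expand a holonomy instead.
Because the center multiplier is not $1$, a second-order term separates stable from unstable eigenvalues, and the exchange allowed in \cite{glr} does not occur.
Lemma \ref{l_tame} is an estimate in the manner of Yomdin \cite{yo} and de la Llave \cite{dl}.
The last step of the proof is a substitute for Journ\'e's lemma \cite{jo}, in which one foliation is replaced by a family of small disks.
\end{remark}

\begin{remark}
The theorems do not cover every element of $\U(M)$, and $\G(M)$ is constructed by perturbations which do not preserve volume.
The diffeomorphisms of \cite{hks} do not belong to $\mathcal{PH}(M)$, so our results do not contain theirs.
\end{remark}

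\section{Center arcs and their holonomies}\label{S_center}

In this section $f\in\U(M)$, $f'\in\U(M')$, and $h$ is a homeomorphism with $h\circ f=f'\circ h$.
Objects associated with $f'$ carry a prime.
We write $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$, and $\F^s_R(z)$, $\F^u_R(z)$ for the open balls of radius $R$ in the leaves through $z$.
The letter $C$ denotes constants which may change from line to line, and $a\asymp b$ means $C^{-1}\leq a/b\leq C$.

We use the following standard facts \cite{hps,pe}.
The invariant bundles are H\"older continuous, and $E^s$, $E^u$ are uniquely integrable.
The strong plaques are $C^\infty$ and, for each $k$, vary continuously in the $C^k$ topology with the point and with $f$.

Put $\sigma(z)=\|Df|_{E^s_z}\|$ and $\sigma_n(z)=\prod_{j=0}^{n-1}\sigma(f^jz)$.
After making the three bundles nearly orthogonal, we can fix $0<\tau<1$ such that
\begin{equation}\label{e_tau}
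\|Df(\xi)\|>\sigma(z)^\tau\quad\text{for all $z$ and all unit vectors }\xi\in E^{cu}_z.
\end{equation}
Since $\log\sigma$ is H\"older, for $z_1\in\F^s_R(z)$ we have
\begin{equation}\label{e_dist}
\sigma_n(z_1)\asymp\sigma_n(z),\qquad d(f^nz,f^nz_1)\leq C\sigma_n(z),
\end{equation}
with constants depending only on $R$.

If $p$ is center-expanding, then $W^s(p)=\F^s(p)$ and $W^u(p)$ is tangent to $E^{cu}$.
Minimality of $\F^s$ and compactness give the first sentence of the following property, and iteration gives the second.
\begin{enumerate}
\item[(M)] For each non-empty open subset $D$ of $W^u(p)$ there is $R$ such that $D$ meets every $\F^s_R(z)$.
For each $\eps>0$, some compact disk in $W^u(p)$ meets every $\F^s_\eps(z)$.
\end{enumerate}
In particular, homoclinic points are dense in $W^s(p)$.
Invariant manifolds always carry their intrinsic topology.

\subsection{Strong leaves and center arcs preserved by the conjugacy}

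\begin{lemma}\label{l_strong}
We have $\dim E^u=\dim E'^u$ and $\dim E^s=\dim E'^s$.
Both $h$ and $h^{-1}$ map sufficiently small unstable plaques into unstable plaques, and likewise for stable plaques.
\end{lemma}

\begin{proof}
Let $q$ be a center-contracting periodic point of $f$, so that $W^u(q)=\F^u(q)$.
The backward iterates of $\Delta=h^{-1}(\F'^u_\eps(hq))$ stay close to those of $q$.
Hence $\Delta\subset W^u_\loc(q)$ and $\dim E'^u\leq\dim E^u$.
Equality holds by symmetry.
By invariance of domain, $\Delta$ is a neighborhood of $q$ in $W^u(q)$, and iteration gives $h(\F^u(q))=\F'^u(hq)$.

By minimality, any small unstable plaque $P$ is a limit of plaques $P_k\subset\F^u(q)$.
The connected sets $h(P_k)$ lie in one leaf and in one foliation box.
A leaf meets a box in countably many plaques, so each $h(P_k)$ lies in a single plaque.
The same is then true of $h(P)$.
The other assertions follow by exchanging $f$ and $f'$ and by passing to the inverse maps.
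\end{proof}

A \emph{center arc} is an embedded $C^1$ arc tangent to $E^c$.
Such arcs pass through every point, by Peano's theorem.
Assertion (ii) below is known \cite{bbi}; we include it because one argument gives both assertions.

\begin{lemma}\label{l_arc}
Let $\gamma$ be an open center arc of $f$.
\begin{enumerate}[\rm (i)]
\item $h(\gamma)$ is a center arc of $f'$.
\item If $\gamma$ is short and $\eps_0$ is small, then $S=\bigcup_{z\in\gamma}\F^s_{\eps_0}(z)$ is a $C^1$ submanifold tangent to $E^{cs}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\eps>0$.
We begin with an observation.
\begin{enumerate}
\item[$(*)$] Suppose that $a_k\neq b_k$ converge to the same point and that their secant lines converge to a line not contained in $E^{cs}$.
Then there are $m_k\to\infty$ with $d(f^{m_k}a_k,f^{m_k}b_k)\geq\eps$ and with the following property.
If $n_k\to\infty$ and $n_k\leq m_k$, then every limit $(a,b)$ of $(f^{n_k}a_k,f^{n_k}b_k)$ satisfies $b\in\F^u_{C\eps}(a)$.
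\end{enumerate}
Indeed, $a_k$ and $b_k$ lie on a disk of dimension $\dim E^u$ and of fixed size which is uniformly transverse to $E^{cs}$.
Under iteration these disks are expanded, and their tangent spaces approach $E^u$ uniformly.
Take for $m_k$ the first time at which the distance of the two points within the iterated disk reaches $2\eps$.

The sets $h(\gamma)$ and $S$ are topological submanifolds.
Suppose that all limits of secant lines of an $l$-dimensional topological submanifold lie in a continuous field of $l$-planes.
Then it is locally a Lipschitz graph over an open subset of such a plane, and it is $C^1$ and tangent to the field.
So it suffices to show that the limit secants of $h(\gamma)$ lie in $E'^{cs}$ and those of $S$ lie in $E^{cs}$.
In case (i), the same argument for the inverse maps then places them in $E'^{cs}\cap E'^{cu}=E'^c$.

Suppose that $a_k,b_k$ give a limit secant for which this fails, and take $m_k$ from $(*)$, applied to $f'$ in case (i).
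Let $z_k,w_k\in\gamma$ be the $h$-preimages of $a_k,b_k$ in case (i), and the points on their stable plaques in case (ii).
Let $n_k$ be the smaller of $m_k$ and the first time at which the iterated subarc $[z_k,w_k]$ has length at least $\eps$.
Then $n_k\to\infty$, and we may assume $f^{n_k}z_k\to z^*$ and $f^{n_k}w_k\to w^*$.

Short center arcs are nearly straight.
Hence $z^*\neq w^*$, whichever of the two times is smaller, and the secant through $z^*,w^*$ is nearly parallel to $E^c$.
But $(*)$ places $z^*$ and $w^*$ on a small unstable plaque.
In case (i) this uses Lemma \ref{l_strong}, and in case (ii) it uses the contraction of stable plaques.
For small $\eps$ this is a contradiction.
\end{proof}

\subsection{Differentiability along center arcs}

A homeomorphism $H:\gamma\to\gamma_1$ between open center arcs is a \emph{stable slide} if $H(w)\in\F^s_R(w)$ for some $R$ and all $w\in\gamma$.
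Unstable slides are defined in the same way, and the next lemma applies to them through $f^{-1}$.

\begin{lemma}\label{l_slide}
\begin{enumerate}[\rm (i)]
\item Let $\gamma$ be an open center arc, $z\in\gamma$ and $z_1\in\F^s(z)$.
Then there is a stable slide from a neighborhood of $z$ in $\gamma$ onto a center arc $\gamma_1$, taking $z$ to $z_1$.
If $z_1\in W^u(p)$ with $p$ center-expanding, then $\gamma_1$ can be chosen in a disk of $W^u(p)$.
\item Every stable slide is differentiable with non-zero derivative at every point.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) After iterating $f$ and shortening $\gamma$, we may assume that $z_1$ lies in the manifold $S$ of Lemma \ref{l_arc}.
Take for $\gamma_1$ an integral curve of $E^c$ in $S$ through $z_1$, or the transverse intersection of $S$ with a small disk of $W^u(p)$ about $z_1$.
The projection of $\gamma_1$ to $\gamma$ along plaques is continuous and injective, and its inverse is the required slide.

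(ii) Fix $z\in\gamma$ and write $\sigma_n=\sigma_n(z)$.
For $w\in\gamma$ near $z$, let $I$ be the subarc $[z,w]$ and $J=H(I)$.
Put $\ell_n=\max\{|f^nI|,|f^nJ|\}$, where $|\cdot|$ is length, and let $n$ be the first integer with $\ell_n\geq\sigma_n^\tau$.

For $j<n$, the arcs $f^jI$ and $f^jJ$ are exponentially short in $j$.
So the oscillations of $\log\|Df|_{E^c}\|$ and $\log\sigma$ on them are bounded by a summable sequence independent of $w$.
Together with \eqref{e_tau}, this shows that $n$ is finite.
Clearly $n\to\infty$ as $w\to z$.
For each fixed $j$ the oscillations tend to zero, and hence
$$|f^nI|=(1+o(1))\,|I|\,\|Df^n|_{E^c_z}\|,\qquad
|f^nJ|=(1+o(1))\,|J|\,\|Df^n|_{E^c_{Hz}}\|.$$
Moreover $\sigma_n(w)\asymp\sigma_n$.
By \eqref{e_dist}, corresponding endpoints of $f^nI$ and $f^nJ$ are at distance at most $C\sigma_n=o(\ell_n)$.
Since $\ell_n\leq C\ell_{n-1}\to0$, the length of each arc is asymptotic to that of its chord.
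Thus $|f^nJ|/|f^nI|\to1$, and
$$\lim_{w\to z}\frac{|J|}{|I|}=\prod_{j\geq0}\frac{\|Df|_{E^c_{f^jz}}\|}{\|Df|_{E^c_{f^jHz}}\|}\in(0,\infty).$$
As $H$ is monotone, this proves (ii).
\end{proof}

Recall that $f$ is \emph{accessible} if any two points are joined by a finite chain of paths, each lying in a leaf of $\F^s$ or $\F^u$.

\begin{cor}\label{c_diff}
Suppose that $f$ is accessible and $p$ is center-expanding.
Then for every $z\in W^u(p)$ one can choose a center arc through $z$, in a disk of $W^u(p)$, along which $h$ is differentiable at $z$.
The choice can be made so that these derivatives are all zero or all non-zero.
\end{cor}

\begin{proof}
By Lemma \ref{l_arc}, $h$ restricts to a monotone map between center arcs.
So it is differentiable at some point $z_0$ of some center arc.
Join $z_0$ to $z$ by a chain whose last leg is stable, possibly of length zero, and apply Lemma \ref{l_slide}\,(i) to each leg.
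If $H:\gamma\to\gamma_1$ is one of the resulting slides, then $H'=hHh^{-1}$ is a slide for $f'$, by Lemmas \ref{l_strong} and \ref{l_arc}.
Since $h|_{\gamma_1}=H'\circ h|_\gamma\circ H^{-1}$, Lemma \ref{l_slide}\,(ii) carries differentiability along the chain, and it preserves the vanishing or non-vanishing of the derivative.
\end{proof}

\section{Regular periodic points and holonomy sequences}\label{S_reg}

In this section we define $\G(M)$.
We then attach to a periodic point numerical sequences from which its eigenvalues and linearizing coordinates can be read.

\subsection{Construction of the open and dense set}

Let $p$ be a center-expanding point of period $N$ of $f\in\U(M)$, and set $F=f^N$.
Write the eigenvalues of $DF(p)$ as
$$\lambda_j\ \text{ on }E^s,\qquad v^{-1}\ \text{ on }E^c,\qquad (v\kappa_i)^{-1}\ \text{ on }E^u.$$
The number $v$ is real, and $v$, $\kappa_i$, $\lambda_j$ all have absolute value less than $1$.
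Let $\nu=(\nu_1,\dots,\nu_{d-1})$ be the list of all the $\kappa_i$ and $\lambda_j$, and put
$$\eps_p=|v|\min_l|\nu_l|^2,\qquad \theta_p=\max\{|v|,\max_j|\lambda_j|\}.$$
Consider the following two conditions.
\begin{enumerate}
\item[(R1)] Monomials $v^i\nu^\alpha$ with different exponents $(i,\alpha)\in\mathbb Z_{\geq0}^d$ and with absolute values at least $\eps_p$ are different numbers.
\item[(R2)] $F$ is linear in a $C^m$ chart at $p$, for some $m$ with $\theta_p^m<\eps_p$.
\end{enumerate}
Since $\eps_p\leq\theta_p^3$, we have $m\geq4$.
By (R1) the eigenvalues are simple.
So we can write points of the chart as $(w,t)$, with $w=((x_i),y)$ and $t=(t_j)$, in such a way that
$$F(w,t)=(A^{-1}w,Bt),\qquad A=\mathrm{diag}((v\kappa_i),v),\qquad B=\mathrm{diag}(\lambda_j).$$
Coordinates belonging to non-real eigenvalues are complex and come in conjugate pairs.
Taylor polynomials are written as complex polynomials in all the coordinates.

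The stable plaque through $(w,0)$ is a graph $\{(\omega_w(t),t)\}$, where $\omega_w$ is $C^m$ and $\omega_w(0)=w$.
Let $a_j(w)$ and $a_{jj}(w)$ be the Taylor coefficients of $t_j$ and $t_j^2$ in $y(\omega_w(t))$.
At the point $(0,t)$, the hyperplane $E^s\oplus E^u$ is the kernel of a unique real form
$$dy+\sum_ib_i(t)\,dx_i .$$
These functions are continuous, and by invariance
\begin{equation}\label{e_hom}
a_j(Aw)=v\lambda_ja_j(w),\quad a_{jj}(Aw)=v\lambda_j^2a_{jj}(w),\quad b_i(Bt)=\kappa_ib_i(t).
\end{equation}
We call $p$ \emph{regular} if (R1) holds and there is a chart as in (R2) such that
\begin{enumerate}
\item[(R3)] none of the functions $a_j$, $a_{jj}$, $b_i$ vanishes identically.
\end{enumerate}
By \eqref{e_hom}, they then do not vanish identically on any neighborhood of $0$.

\begin{lemma}\label{l_generic}
Every $C^\infty$-neighborhood of $f$ contains a non-empty open set on which the continuation of $p$ is regular.
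\end{lemma}

\begin{proof}
After a perturbation, the eigenvalues of $DF(p)$ satisfy no non-trivial multiplicative relation with integer exponents.
Only finitely many monomials have absolute value at least $\eps_p/2$, so (R1) holds near $f$.

We use Sternberg's theorem in the following form \cite{st2,se}.
Given $m$ and a hyperbolic matrix $L_0$, there is $K\geq m$ such that a $C^\infty$ germ is $C^m$-linearizable whenever its linear part is close to $L_0$ and has no resonance of order at most $K$.
Thus, for any given large $m$, (R2) holds on a neighborhood of $f$.

We next show that (R3) is an open condition there if $m$ is large.
Work in a smooth chart translated so that $p=0$.
Put $L=DF(0)$, and normalize the linearization $\Phi$ by $D\Phi(0)=I$.
There are constants $\Lambda>1>\theta$, independent of $m$ and uniform near $f$, such that for $z\in W^u_\loc(p)$ we have $|F^{-n}z|\leq C\theta^n$, while $L^n$ and the first two derivatives of $F^{-n}$ at $z$ have norm at most $\Lambda^n$.
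Choose $m$ with $\Lambda^3\theta^{m-2}<1$.
If $Q$ is a $C^m$ map with vanishing $(m-1)$-jet at $0$, then the $2$-jet of $L^n\circ Q\circ F^{-n}$ at $z$ is $O((\Lambda^3\theta^{m-2})^n)$.

Let $P$ be the Taylor polynomial of $\Phi$ of degree $m-1$.
By non-resonance, it is determined by the jet of $F$ and depends continuously on $f$.
Taking $Q=\Phi-P$ shows that the $2$-jet of $\Phi=L^n\Phi F^{-n}$ at $z$ is the limit of the $2$-jets of $L^nPF^{-n}$.
Taking $Q=LPF^{-1}-P$ shows that the convergence is uniform in $f$.
So the $2$-jet of $\Phi$ along $W^u_\loc(p)$ depends continuously on $f$.
For large $m$ the same holds along $W^s_\loc(p)$.
Hence $a_j,a_{jj},b_i$ depend continuously on $f$.

It remains to make each of these functions non-zero, one after the other.
Take a homoclinic point $z\neq p$ and a small ball about $z$ which avoids the rest of the closure of its $f$-orbit.
Replace $f$ by $\psi\circ f$, where $\psi$ is close to the identity, is supported in the ball and fixes $z$.
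The germ of $F$ at $p$ is unchanged, so we keep the chart.
For large $l$, the new germ of the stable leaf at $F^{-l}z\in W^u_\loc(p)$ is $F^{-l}\psi^{-1}(\F^s(z))$.
The new strong unstable space at $F^lz\in W^s_\loc(p)$ is $DF^lD\psi(E^u_z)$.
By choosing $\psi$, we can realize any small change of the $2$-jet of the former, or any small change of the latter.
This makes any prescribed one of $a_j$, $a_{jj}$, $b_i$ non-zero.
\end{proof}

Let $N(f)$ be the least period of a center-expanding point of $f$.
We define $\G(M)$ to be the $C^\infty$-interior of the set of $f\in\U(M)$ such that
\begin{itemize}
\item all periodic points of period at most $N(f)$ are hyperbolic, and
\item all center-expanding points of period $N(f)$ are regular.
\end{itemize}
The first condition is dense by the Kupka--Smale theorem.
Near a diffeomorphism satisfying it, $N$ is constant, and the points concerned are the continuations of finitely many hyperbolic points.
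So Lemma \ref{l_generic} shows that $\G(M)$ is dense in $\U(M)$.

\subsection{Expansion of the holonomy sequences}

Let $p$ be regular.
The coordinates $w$ on $W^u_\loc(p)$ and $t$ on $W^s_\loc(p)$ extend by the dynamics to global linearizing coordinates
$$\widehat w=((\widehat x_i),\widehat y)\ \text{ on }W^u(p),\qquad \widehat t=(\widehat t_j)\ \text{ on }W^s(p).$$
These are $C^\infty$.
Indeed, by (R1) the contractions $F^{-1}|_{W^u(p)}$ and $F|_{W^s(p)}$ have no resonances, so they have $C^\infty$ linearizations \cite{st1}.
In those coordinates each of our functions is a $C^m$ eigenfunction whose eigenvalue has absolute value greater than $\theta_p^m$.
Iterating the eigenvalue equation shows that it equals its Taylor polynomial of degree $m-1$.

On $W^u(p)$, the invariant bundles $E^u$ and $\ker d\widehat y$ agree at $p$, and hence everywhere by domination.
So the level sets of $\widehat y$ are exactly the leaves of $\F^u$ in $W^u(p)$.

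Let $z=(0,t)\in W^s_\loc(p)\cap W^u(p)$ be a homoclinic point near $p$.
Let $H_z$ be the holonomy along stable plaques from a neighborhood of $p$ in $W^u(p)$ to a neighborhood of $z$ in $W^u(p)$.
For $w\in W^u_\loc(p)$ near $p$ and large $n$, define the \emph{holonomy sequence}
$$\Theta_n(w,z)=\widehat y\bigl(H_z(F^{-n}w)\bigr).$$
Let $\mathcal E$ be the finite set of numbers $v^i\kappa^\alpha\lambda^\beta$ of absolute value at least $\eps_p$, where $\alpha,\beta$ are non-negative multi-indices and $i\geq\max\{1,|\alpha|\}$.
By (R1),
\begin{equation}\label{e_not}
v\kappa_i^2\notin\mathcal E\quad\text{for every }i.
\end{equation}

\begin{lemma}\label{l_exp}
For fixed $w$ and $z=(0,t)$, as $n\to\infty$,
$$\Theta_n(w,z)=\widehat y(z)+\sum_{\mu\in\mathcal E}C_\mu(w,z)\,\mu^n+o(\eps_p^n).$$
There is a number $e(z)\neq0$ such that
\begin{equation}\label{e_coef}
\begin{aligned}
C_v&=e(z)\,y(w), & C_{v\kappa_i}&=e(z)\,b_i(t)\,x_i(w),\\
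C_{v\lambda_j}&=e(z)\,a_j(w)\,t_j,\qquad & C_{v\lambda_j^2}&=e(z)\,a_{jj}(w)\,t_j^2 .
\end{aligned}
\end{equation}
Each coefficient in \eqref{e_coef} is non-zero for some pairs $(w,z)$ arbitrarily close to $(p,p)$.
\end{lemma}

\begin{proof}
A small disk of $W^u(p)$ about $z$ is a $C^m$ graph $\{(X,g(X))\}$ with $g(0)=t$.
Put $Y(X)=\widehat y(X,g(X))$.
On the tangent space of this disk at $z$, the forms $d\widehat y$ and $dy+\sum b_i(t)dx_i$ have the same kernel $E^u_z$.
Therefore
$$DY(0)=e(z)\Bigl(dy+\sum_ib_i(t)\,dx_i\Bigr),\qquad e(z)\neq0 .$$

Let $\mathsf A$, $\mathsf B$ be small real linear maps which are diagonal in our coordinates, with entries $((U_i),V)$ and $(\Lambda_j)$ respectively.
By the implicit function theorem, the equation $s=g(\mathsf A\,\omega_w(\mathsf Bs))$ has a $C^m$ solution $s=s(\mathsf A,\mathsf B)$ with $s(0,\mathsf B)=t$.
Put $\Theta(\mathsf A,\mathsf B)=Y(\mathsf A\,\omega_w(\mathsf Bs))$.
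The stable plaque through $F^{-n}w$ is $\{(A^n\omega_w(B^ns),s)\}$, so
$$\Theta_n(w,z)=\Theta(A^n,B^n).$$

We have $\Theta(0,\mathsf B)=\widehat y(z)$, and the part of $\Theta$ of first order in $\mathsf A$ is
$$e(z)\Bigl(V\,y(\omega_w(\mathsf Bt))+\sum_ib_i(t)\,U_i\,x_i(\omega_w(\mathsf Bt))\Bigr).$$
Now substitute $(A^n,B^n)$ in the Taylor formula of degree $m-1$ for $\Theta$.
The remainder is $O(\theta_p^{mn})=o(\eps_p^n)$.
Every non-constant monomial $V^aU^\alpha\Lambda^\beta$ which occurs has $a+|\alpha|\geq1$, and it becomes $(v^{a+|\alpha|}\kappa^\alpha\lambda^\beta)^n$.
By (R1), each $\mu\in\mathcal E$ arises from only one monomial.
This gives the expansion and \eqref{e_coef}.

The last assertion follows from (R3), the continuity of $b_i$ and the density of homoclinic points in $W^s(p)$.
\end{proof}

\section{Proof of Theorem \ref{thm_A}}\label{S_PA}

Let $f$, $f'$ and $h$ be as in Theorem \ref{thm_A}.
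A hyperbolic periodic point is center-expanding exactly when its unstable manifold has dimension $\dim E^u+1$, and $\dim E^u=\dim E'^u$ by Lemma \ref{l_strong}.
Suppose, say, that $N(f)\leq N(f')$.
Then $h$ sends a center-expanding point of period $N(f)$ to a hyperbolic point, which must be center-expanding.
So $N(f)=N(f')$, and $h$ matches the center-expanding points of this period.
In particular, both $p$ and $p'=h(p)$ are regular.

\begin{lemma}\label{l_center}
We have $v=v'$, and $\widehat y'\circ h$ is a constant multiple of $\widehat y$ on $W^u(p)$.
\end{lemma}

\begin{proof}
We first show that $f$ is accessible.
Choose a homoclinic point $z=(0,t)$ with $b_1(t)\neq0$, and $w$ with $y(w)=0$ and $x_1(w)\neq0$.
By Lemma \ref{l_exp}, $\Theta_n(w,z)\neq\widehat y(z)$ for infinitely many $n$.
So $\widehat y\circ H_z$ is not constant on a small ball about $p$ in $\F^u(p)$, and its image contains an open interval $I$.
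The level sets of $\widehat y$ are unstable leaves, so every point of $\widehat y^{-1}(I)$ can be reached from $p$.
By (M), this set meets every stable leaf.
Thus $f$ is accessible.

By Lemma \ref{l_strong}, $\widehat y'\circ h=\bar h\circ\widehat y$ for a homeomorphism $\bar h$ of $\R$, and $\bar h(vy)=v'\bar h(y)$.
The functions $\widehat y$ and $\widehat y'$ are $C^1$ coordinates on center arcs in $W^u(p)$ and $W^u(p')$.
By Corollary \ref{c_diff}, $\bar h$ is differentiable everywhere, and its derivative vanishes everywhere or nowhere.
As $\bar h$ is not constant, its derivative $c$ at $0$ is non-zero.
Hence $v=v'$ and $\bar h(y)=\lim_n v^{-n}\bar h(v^ny)=cy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Rescale $y'$ so that $\widehat y'\circ h=\widehat y$.
By Lemma \ref{l_strong}, $h\circ H_z=H'_{hz}\circ h$ near $p$.
Hence $\Theta_n(w,z)=\Theta'_n(hw,hz)$ for $w,z$ near $p$ and large $n$.
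A finite sum $\sum c_\mu\mu^n$ over distinct numbers with $|\mu|\geq\eps$ is $o(\eps^n)$ only if all $c_\mu$ vanish.
So Lemma \ref{l_exp} gives
\begin{equation}\label{e_match}
C_\mu(w,z)=C'_\mu(hw,hz)\qquad\text{whenever }|\mu|\geq\max\{\eps_p,\eps_{p'}\},
\end{equation}
where we set $C_\mu=0$ for $\mu\notin\mathcal E$ and $C'_\mu=0$ for $\mu\notin\mathcal E'$.

We claim that the lists $\nu$ and $\nu'$ have the same entries.
Suppose not, and let $\nu_*$ have the largest absolute value among the numbers occurring in only one list.
By symmetry, assume that it occurs in $\nu$.
Each list has $d-1$ distinct entries, so some entry of $\nu'$ does not occur in $\nu$, and its absolute value is at most $|\nu_*|$.
Thus $|v\nu_*|\geq\max\{\eps_p,\eps_{p'}\}$.
Since $C_{v\nu_*}\not\equiv0$, \eqref{e_match} gives $v\nu_*\in\mathcal E'$.
Therefore
$$\nu_*=v^{i-1}\nu'^{\,\alpha}\quad\text{for some }i\geq1\text{ and some multi-index }\alpha\geq0.$$
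The right side is not a single entry of $\nu'$.
So every entry of $\nu'$ occurring in it has absolute value greater than $|\nu_*|$, and hence belongs to $\nu$.
Then $\nu_*$ is a monomial in $v$ and the other entries of $\nu$, which contradicts (R1).
This proves the claim, and so $\eps_p=\eps_{p'}$.

Since $C_{v\lambda_j^2}\not\equiv0$, \eqref{e_match} now gives $v\lambda_j^2\in\mathcal E'$.
By \eqref{e_not} for $f'$, $\lambda_j$ is not one of the $\kappa_i'$.
After renumbering, $\lambda_j=\lambda_j'$ and $\kappa_i=\kappa_i'$ for all $i,j$.
This proves (1).

Taking $\mu=v$ in \eqref{e_match} gives $e(z)=e'(hz)$.
Taking $\mu=v\kappa_i$ and $\mu=v\lambda_j$, and writing $z=(0,t)$ and $hz=(0,t')$, we then get
$$b_i(t)\,x_i(w)=b_i'(t')\,x_i'(hw),\qquad a_j(w)\,t_j=a_j'(hw)\,t_j'.$$
In the first identity fix $z$ with $b_i(t)\neq0$.
It shows that $x_i'\circ h$ is a non-zero constant multiple of $x_i$ near $p$ in $W^u(p)$.
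In the second fix $w$ with $a_j(w)\neq0$.
It shows that $t_j'\circ h$ is a non-zero constant multiple of $t_j$ at homoclinic points near $p$, and hence near $p$ in $W^s(p)$ by density.
These relations extend to the global invariant manifolds by the dynamics.
Together with Lemma \ref{l_center}, they prove (2).
\end{proof}

\section{Proof of Theorem \ref{thm_B}}\label{S_PB}

Keep $f$, $f'$, $h$ and $p$ as in Theorem \ref{thm_A}.
We know that $h$ is $C^\infty$ on $W^s(p)$ and on $W^u(p)$, but we have no bounds far from $p$.
We first obtain uniform bounds on small disks in these manifolds.
In $W^u(p)$ the disks must shrink, since $E^{cu}$ is not uniformly expanded.
By domination, however, they remain much larger than the gaps between them, and this is enough to prove smoothness.

Embed $M'$ in a Euclidean space $\R^q$, and extend $f'$ and $f'^{-1}$ to smooth maps $\R^q\to\R^q$ with compact support.
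We write $\B$ for a closed Euclidean unit ball.
Norms of derivatives are supremum norms, and $\|\cdot\|_{C^k}$ is the largest of those of order at most $k$.

\begin{lemma}\label{l_tame}
Let $G:\R^q\to\R^q$ be smooth with compact support, let $0<\theta<1$, and let $k$ satisfy $\theta^k\|DG\|\leq1/4$.
Then there is $\eta>0$ with the following property.
If $T:\B\to\B$ satisfies $\|DT\|\leq\theta$ and $\|T\|_{C^k}\leq1$, and if $\varphi:\B\to\R^q$ is $C^k$ with $\operatorname{diam}\varphi(\B)\leq\eta$, then
$$\|D^k(G\circ\varphi\circ T)\|\leq\tfrac12\|D^k\varphi\|+1 .$$
\end{lemma}

\begin{proof}
Put $K=\|D^k\varphi\|$ and assume $\eta\leq1$.
The interpolation inequality for $\varphi-\varphi(0)$ gives
\begin{equation}\label{e_interp}
\|D^i\varphi\|\leq C\eta^{1-i/k}(1+K)^{i/k}\qquad(1\leq i\leq k).
\end{equation}
In the chain rule for $D^k(G\circ\varphi\circ T)$, the term containing $D^k\varphi$ has norm at most $\|DG\|\theta^kK\leq K/4$.
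Every other term is bounded by $C\|D^{i_1}\varphi\|\cdots\|D^{i_l}\varphi\|$, where $I=i_1+\dots+i_l\leq k$ and either $l\geq2$ or $I<k$.
By \eqref{e_interp}, this is at most $C\eta^{l-I/k}(1+K)\leq C\eta^{1/k}(1+K)$.
It suffices to take $\eta$ small.
\end{proof}

Fix a compact disk $D\subset W^u(p)$ with $p$ in its interior.

\begin{lemma}\label{l_disk}
For every $k\geq2$ there are $r>0$ and $C$ with the following property.
Consider either of the two cases
\begin{enumerate}
\item[\rm (s)] $z\in W=W^s(p)$, $E=E^s_z$ and $\varrho=r$;
\item[\rm (cu)] $z=f^nz_0\in W=f^n(W^u(p))$ with $z_0\in D$ and $n\geq0$, $E=E^{cu}_z$ and $\varrho=r\sigma_n(z_0)^\tau$.
\end{enumerate}
Then $W$ contains a disk parametrized on the unit ball of $E$ by
$$\Pi(\xi)=\exp_z\bigl(\varrho\,(\xi+\phi(\xi))\bigr),$$
where $\phi$ takes values in the other summand of $E^s_z\oplus E^{cu}_z$, and
$$\phi(0)=0,\quad D\phi(0)=0,\quad\|\phi\|_{C^k}\leq1,\quad\|h\circ\Pi\|_{C^k}\leq C .$$
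\end{lemma}

\begin{proof}
We may assume that $k$ is large.
In case (cu), put $z_j=f^jz_0$ and $\varrho_j=r\sigma_j(z_0)^\tau$, and use the charts $\zeta\mapsto\exp_{z_j}(\varrho_j\zeta)$.
On bounded sets of these charts, $f$ is $O(r)$-close in $C^k$ to the linear map $\sigma(z_j)^{-\tau}Df(z_j)$.
This map uniformly expands $E^{cu}$ by \eqref{e_tau}, and it uniformly contracts $E^s$ because $\tau<1$.

In the first chart, $W^u(p)$ contains a graph $\phi_0$ over the unit ball with $\|\phi_0\|_{C^k}=O(r)$.
If $\|\phi_j\|_{C^k}\leq1$, then the graph transform $\phi_{j+1}$ is defined on the unit ball, and
$$\|\phi_{j+1}\|_{C^k}\leq\sigma(z_j)^{1-\tau}+O(r)\leq1$$
for small $r$.
This defines the parametrizations $\Pi_j$.
The maps $T_j=\Pi_j^{-1}\circ f^{-1}\circ\Pi_{j+1}$ fix $0$ and are $O(r)$-close in $C^k$ to uniform linear contractions.
Hence $\|DT_j\|\leq\theta$ and $\|T_j\|_{C^k}\leq1$ for small $r$, with $\theta<1$ independent of $k$.

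The maps $\varphi_j=h\circ\Pi_j$ satisfy
$$\varphi_{j+1}=f'\circ\varphi_j\circ T_j .$$
By Theorem \ref{thm_A}, $\varphi_0$ is smooth, with $C^k$ norm bounded independently of $z_0\in D$.
By uniform continuity of $h$, all the $\varphi_j$ have images of diameter at most $\eta$ if $r$ is small.
Lemma \ref{l_tame} gives $\|D^k\varphi_j\|\leq\max\{\|D^k\varphi_0\|,2\}$ for all $j$, and \eqref{e_interp} bounds the lower derivatives.

In case (s), write $z=f^{-n}z_0$ with $z_0$ in a fixed compact neighborhood of $p$ in $W^s(p)$.
Put $z_j=f^{-j}z_0$ and $\varrho_j=r$.
Stable plaques are uniformly $C^k$, so their graphs in the rescaled charts satisfy $\|\phi_j\|_{C^k}=O(r)$.
The maps $T_j=\Pi_j^{-1}\circ f\circ\Pi_{j+1}$ are $O(r)$-close in $C^k$ to $Df|_{E^s}$.
The preceding paragraph now applies with $f'^{-1}$ in place of $f'$.
\end{proof}

Fix $0<\delta<1$ such that $E^s$ and $E^{cu}$ are $\delta$-H\"older and $(1+\delta)\tau\leq1-\delta$.
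From now on we work in a compact part of a smooth chart of $M$, and identify points and vectors with elements of $\R^d$.

\begin{lemma}\label{l_curve}
\begin{enumerate}[\rm (i)]
\item For every $k\geq2$ there is $C$ such that the following holds for all small $\rho$.
For every point $a$ and every $\xi\in E^s_a\cup E^{cu}_a$ with $|\xi|\leq\rho$, there is a smooth curve $c:[0,k]\to\R^d$ such that
$$|c(s)-a-s\xi|\leq C\rho^{1+\delta},\qquad
|c^{(i)}|+|(h\circ c)^{(i)}|\leq C\rho^{\delta i}\quad(1\leq i\leq k).$$
\item $h$ is $\delta$-H\"older.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In each of the cases (s) and (cu), Lemma \ref{l_disk} provides a disk whose center $z$ and size $\varrho$ satisfy
\begin{equation}\label{e_gap}
|z-a|\leq C\rho^{1+\delta},\qquad\varrho\geq C^{-1}\rho^{1-\delta}.
\end{equation}
In case (s) this follows from the density of $W^s(p)$.
In case (cu), choose $n$ with $\sigma_n(f^{-n}a)\asymp\rho^{1+\delta}$.
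By (M), there is $z_0\in D\cap\F^s_R(f^{-n}a)$, with $R$ fixed.
Then \eqref{e_gap} holds for $z=f^nz_0$, by \eqref{e_dist} and the choice of $\delta$.

Take the disk of the type corresponding to $\xi$, and $\tilde\xi\in E$ with $|\tilde\xi-\xi|\leq C\rho^{1+\delta}$.
Put $c(s)=\Pi(s\tilde\xi/\varrho)$.
Since $|\tilde\xi|/\varrho\leq C\rho^\delta$, this curve is defined on $[0,k]$ for small $\rho$, and the bounds on derivatives follow from Lemma \ref{l_disk}.
Moreover $c(0)=z$, $c'(0)=\tilde\xi$ and $|c''|\leq C\rho^2/\varrho\leq C\rho^{1+\delta}$.
This gives the first inequality.

(ii) By case (s) of Lemma \ref{l_disk}, $h$ is uniformly Lipschitz on the plaques of $W^s(p)$.
By density and continuity it is so on all stable plaques.
Let $|a-b|=\rho$ be small, and take a disk of type (cu) satisfying \eqref{e_gap}.
The stable plaques through $a$ and $b$ meet it within distance $C\rho$, at points $\Pi(\xi_a)$, $\Pi(\xi_b)$ with $|\xi_a|,|\xi_b|\leq C\rho/\varrho$.
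Hence $|h(a)-h(b)|\leq C\rho+C\rho/\varrho\leq C\rho^\delta$.
\end{proof}

Write $S_\xi u(z)=u(z+\xi)$ and $\Delta_\xi=S_\xi-\mathrm{id}$.
We use the description of H\"older spaces by finite differences \cite{tr}.
If $u$ is continuous, $l>\beta$, and $\Delta_\xi^lu(z)=O(|\xi|^\beta)$ locally uniformly in $z$, then $u$ is locally $C^\alpha$ for every non-integer $0<\alpha\leq\beta$.

\begin{proof}[Proof of Theorem \ref{thm_B}]
Suppose that $h$ is $C^\alpha$ for a non-integer $\alpha\geq\delta$.
By Lemma \ref{l_curve}\,(ii) this holds for $\alpha=\delta$.
Choose $k$ with $\delta k\geq\alpha+1$.
We will prove that, uniformly in $z$,
\begin{equation}\label{e_gain}
|\Delta_\xi^{2k}h(z)|\leq C|\xi|^{\alpha+\delta^2}\quad\text{for all small }\xi\in\R^d .
\end{equation}

Fix $z$, let $P$ be the Taylor polynomial of $h$ at $z$ of degree $\lfloor\alpha\rfloor$, and put $Q=h-P$.
If $a,b$ are within $C\rho$ of $z$ and $|a-b|\leq C\rho^{1+\delta}$, then
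\begin{equation}\label{e_Q}
|Q(a)-Q(b)|\leq C\rho^{\alpha+\delta^2}.
\end{equation}
For $\alpha<1$ this follows from $(1+\delta)\alpha\geq\alpha+\delta^2$.
For $\alpha>1$ it follows from the bound $|DQ|\leq C\rho^{\alpha-1}$ on the ball in question.

Let $\xi\in E^s_z\cup E^{cu}_z$ with $|\xi|\leq\rho$, and let $|a-z|\leq C\rho$.
Then $\xi$ is within $C\rho^{1+\delta}$ of its orthogonal projection to the corresponding space at $a$.
So there is a curve $c$ satisfying the estimates of Lemma \ref{l_curve}\,(i) for $a$ and $\xi$.
The coefficients of $P$ are bounded, so the chain rule gives $|(Q\circ c)^{(k)}|\leq C\rho^{\delta k}$.
Since $\deg P<k$, \eqref{e_Q} yields
\begin{equation}\label{e_partial}
\Delta_\xi^kh(a)=\Delta_\xi^kQ(a)=\Delta_1^k(Q\circ c)(0)+O(\rho^{\alpha+\delta^2})=O(\rho^{\alpha+\delta^2}).
\end{equation}

Write a general vector as $\xi=\xi_1+\xi_2$ with $\xi_1\in E^s_z$ and $\xi_2\in E^{cu}_z$, and put $\rho=\max\{|\xi_1|,|\xi_2|\}\asymp|\xi|$.
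We have $\Delta_\xi=\Delta_{\xi_1}+S_{\xi_1}\Delta_{\xi_2}$, and these operators commute.
Every term in the binomial expansion of $\Delta_\xi^{2k}$ contains $\Delta_{\xi_1}^k$ or $\Delta_{\xi_2}^k$.
Hence \eqref{e_partial} implies \eqref{e_gain}.

Thus $h$ is $C^{\alpha'}$ for every non-integer $0<\alpha'\leq\alpha+\delta^2$.
The gain $\delta^2$ does not depend on $\alpha$, so $h$ is $C^\infty$.
The hypotheses are symmetric in $f$ and $f'$, so $h^{-1}$ is $C^\infty$ as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c_C}]
We use \cite[Theorem C]{cp}.
Among $C^1$ partially hyperbolic diffeomorphisms with one-dimensional center, there is a $C^1$-open and dense set each of whose elements has a proper trapping region, is Anosov, or has both strong foliations robustly minimal.
Each of these three conditions is open, and the first excludes transitivity.

Let $\mathcal V$ be the set of the third kind, with the closure of the set of Anosov diffeomorphisms removed.
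For an element of $\mathcal V$, the bundle $E^c$ is neither uniformly contracted nor uniformly expanded.
So there is an ergodic measure with non-negative center exponent, and also one with non-positive center exponent.
By the ergodic closing lemma \cite{ma} and Franks' lemma \cite{fr}, the existence of a center-expanding periodic point is a $C^1$-dense condition in $\mathcal V$, and so is the existence of a center-contracting one.
Both conditions are open.
Hence the smooth elements of a $C^1$-open and dense subset $\mathcal V_0$ of $\mathcal V$ belong to $\U(M)$.

Let $\mathcal O$ consist of the elements of $\mathcal{PH}(M)$ which have a proper trapping region, are Anosov, or lie in $\mathcal V_0\cap\G(M)$.
An element of $\G(M)$ has periodic points with unstable manifolds of different dimensions, so it is not conjugate to an Anosov diffeomorphism.
The corollary now follows from Theorem \ref{thm_B}.
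\end{proof}

We end with the complete set of moduli.
Let $f\in\G(M)$ with $\dim E^s=1$, and let $p$ be center-expanding of period $N(f)$.
For $j=0,1$, put
$$\mathcal H_j(f,p)=\bigl\{\bigl(\widehat w(f^jz),\widehat t(z)\bigr)\,;\ z\in W^s(p),\ f^jz\in W^u(p)\bigr\}\subset\R^{d-1}\times\R .$$
By transversality these sets are discrete.
Consider the pair $(\mathcal H_0,\mathcal H_1)$ up to the simultaneous action of $\mathrm{GL}(d-1,\R)\times\mathrm{GL}(1,\R)$.
Let $\mathcal H(f)$ be the finite set of classes obtained as $p$ varies.

\begin{mcorollary}\label{c_D}
Let $f,f'\in\G(M)$ have one-dimensional bundles $E^s$, as is always the case when $\dim M=3$.
Then the following are equivalent.
\begin{enumerate}[\rm (1)]
\item $f$ and $f'$ are topologically conjugate.
\item $f$ and $f'$ are $C^\infty$ conjugate.
\item $\mathcal H(f)=\mathcal H(f')$.
\end{enumerate}
\end{mcorollary}

\begin{proof}
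Theorem \ref{thm_B} shows that (1) and (2) are equivalent, and Theorem \ref{thm_A} shows that they imply (3).

Assume (3).
For suitable $p,p'$ we obtain maps $h^u:W^u(p)\to W^u(p')$ and $h^s:W^s(p)\to W^s(p')$, linear in our coordinates, which match the sets $\mathcal H_j$.
The matching of $\mathcal H_0$ says that $h^u$ and $h^s$ restrict to the same bijection between the sets of homoclinic points.

First, $h^s$ is uniformly continuous for arc length.
Given $\eps>0$, take by (M) a compact disk $D'\subset W^u(p')$ meeting every stable arc of length $\eps$.
The disk $(h^u)^{-1}(D')$ is compact and transverse to $\F^s$, so there is $\eta>0$ such that no stable arc of length at most $\eta$ meets it twice.
The $h^s$-image of such an arc in $W^s(p)$ meets $D'$ at most once, and therefore has length at most $2\eps$.

Now let $z_k\in W^s(p)$ converge in $M$ to a point $z$.
By (M) there is $a\in W^u(p)\cap\F^s_\eta(z)$.
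For large $k$ there are points $a_k\in\F^s_\eta(z_k)\cap W^u(p)$ converging to $a$ in $W^u(p)$.
Since $h^s(a_k)=h^u(a_k)\to h^u(a)$, we get
$$\limsup_{k\to\infty}d\bigl(h^s(z_k),h^u(a)\bigr)\leq2\eps .$$
As $\eps$ is arbitrary, $h^s(z_k)$ converges to a limit depending only on $z$.
So $h^s$ extends to a continuous map $h:M\to M$.
Taking $a=z$ shows that $h=h^u$ on $W^u(p)$.
The same argument applies to $(h^s)^{-1}$, so $h$ is a homeomorphism.

Finally, the matching of $\mathcal H_1$ gives $f'(h(z))=h(f(z))$ for $z\in W^s(p)\cap f^{-1}(W^u(p))$.
This set is dense in $M$, by (M) for $f^{-1}(p)$.
Hence $h$ is a conjugacy, which proves (1).
\end{proof}

\end{document}
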